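# A counterexample to Arnol'd's chord conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every odd dimension at least 19 we construct a closed manifold with a smooth contact form and a closed Legendrian submanifold that has no Reeb chord. In dimension at least 35, every closed overtwisted contact manifold carries such a form and such a Legendrian. We also show that Lagrangian Poincaré recurrence fails for monotone Lagrangians. The Reeb flow near the Legendrian is explicit, and chords are excluded by the fact that a quaternion division algebra has no zero divisors.

## 1. Introduction

All contact structures are cooriented. A *Reeb chord* of a Legendrian $\Lambda$ is a trajectory $\gamma:[0,T]\to M$ of the Reeb field with $T>0$ and $\gamma(0),\gamma(T)\in\Lambda$. The endpoints may coincide. The following conjecture originates in [A]; we state it as in [Z, Conjecture 1.1].

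**Chord conjecture.** *Every closed Legendrian in a closed contact manifold has a Reeb chord, for every contact form.*

### Previous results

The conjecture has been proved in the following cases.

- Mohnke [Mo] proved it for boundaries of subcritical Weinstein domains, including the standard spheres.
- Hutchings and Taubes [HT] proved it for all contact 3-manifolds, tight or overtwisted.
- Zhou [Z] proved it for boundaries of Liouville domains with vanishing symplectic cohomology, and for aspherical Legendrians when the domain has a $k$-semi-dilation.
- Broćić, Cant and Shelukhin [BCS] proved it for Legendrians isotopic to conormal bundles. The recent papers [R1, R2] treat further cosphere bundles, notably those of tori.
- Shelukhin [Sh] proved it for Brieskorn manifolds and many prequantization bundles. More generally, he treats manifolds with a positive loop of contactomorphisms whose symplectization satisfies a Chekanov-type inequality.

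To my knowledge, no counterexample was known in any dimension. The known counterexamples to the *strong* chord conjecture, which asks for distinct endpoints, do have chords.

### New results

**Theorem A.** *For every $n\ge 9$ there are a closed connected manifold $M^{2n+1}$, a smooth contact form on $M$, and a closed connected embedded Legendrian $\Lambda\subset M$ with no Reeb chord.*

The Legendrian is diffeomorphic to $\big(\Gamma\backslash(\mathrm{SL}_2\mathbb R\times \mathrm{SL}_2\mathbb R)\big)\times T^{n-6}$, where $\Gamma$ is a cocompact lattice.

**Theorem B.** *Every closed connected overtwisted contact manifold of dimension at least 35 has a smooth contact form and a closed Legendrian with no Reeb chord.*

For example, the conjecture fails for every overtwisted structure on $S^{35}$. By contrast, the Weinstein conjecture holds on all closed overtwisted manifolds [AH, BEM].

The construction also has a consequence in standard symplectic space. The Lagrangian Poincaré recurrence conjecture of Ginzburg and Viterbo was disproved by Broćić and Shelukhin [BS], using tori with irrational periods. They singled out rational Lagrangians as the class for which it might still hold. It fails even for monotone ones.

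**Theorem C.** *For every $d\ge40$ there are a closed monotone Lagrangian $L\subset\mathbb R^{2d}$ and a compactly supported autonomous Hamiltonian whose time-one map $\varphi$ satisfies $\varphi^k(L)\cap L=\emptyset$ for all $k\neq0$.*

In particular, a ball contains infinitely many pairwise disjoint Hamiltonian images of one monotone Lagrangian. After rescaling, the example fits in any Darboux chart.

We do not settle the chord conjecture for fillable contact manifolds, or in dimensions 5 to 17.

### The idea

The main step is the following explicit statement.

**Theorem D.** *There are an open 19-manifold $Y$ with a contact form $\alpha$, a compact connected set $K\subset Y$ invariant under the Reeb flow, and a closed Legendrian $\Lambda\subset K$ with no Reeb chord.*

It is easy to avoid chords if a Legendrian can escape to infinity. The difficulty is to confine its orbit to a compact set without creating chords.

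We use pairs $(A,B)$ of real $2\times2$ matrices, and let the escape take place in the variable $B$. In the variable $A$, two points of the Legendrian that could be joined by a chord differ by a *singular* matrix. We then divide by a lattice in which every nonzero element has $A$ *invertible*. The orbit becomes relatively compact, and no chord is created.

Section 2 constructs the lattice, and Section 3 an auxiliary torus. Section 4 proves Theorem D. Section 5 deduces Theorems A and B from the $h$-principle of Borman, Eliashberg and Murphy. Section 6 proves Theorem C.

## 2. The lattice

Let $G=\mathrm{SL}_2(\mathbb R)$ and $V=M_2(\mathbb R)\times M_2(\mathbb R)$. The group $G\times G$ acts on $V$ by left multiplication. Write $A_1,A_2$ for the columns of a matrix $A$. The formula
$$
\Omega\big((A,B),(A',B')\big)=\det(A_1,A_1')+\det(A_2,A_2')+\det(B_1,B_2')+\det(B_2,B_1')
$$
defines a $G\times G$-invariant symplectic form on $V$.

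**Lemma 1.** *There are a discrete cocompact subgroup $\Gamma\subset G\times G$ and a $\Gamma$-invariant lattice $\Delta\subset V$ such that*

1. $\Omega(\Delta,\Delta)\subset\mathbb Z$;
2. *if $(A,B)\in\Delta$ and $\det A=0$, then $(A,B)=0$.*

*Proof.* Let $F=\mathbb Q(\delta)$ with $\delta^2=2$. Let $\mathcal D$ be the quaternion algebra over $F$ with
$$
\mathbf i^2=\delta,\qquad \mathbf j^2=5,\qquad \mathbf{ij}=-\mathbf{ji}.
$$
Let $\mathcal O$ be the order spanned over $\mathbb Z[\delta]$ by $1,\mathbf i,\mathbf j,\mathbf{ij}$. The reduced norm is
$$
\operatorname{nrd}(x_0+x_1\mathbf i+x_2\mathbf j+x_3\mathbf{ij})=(x_0^2-\delta x_1^2)-5(x_2^2-\delta x_3^2).
$$

The ring $\mathbb Z[\delta]/5$ is the field with 25 elements. In it $\delta$ is not a square, since $\delta^{12}=64=-1$. Suppose $w\in\mathcal O$ has norm zero. Reduction modulo 5 shows that 5 divides $x_0$ and $x_1$. Dividing the norm by 5 and reducing again shows that 5 divides $x_2$ and $x_3$. By descent, $w=0$. Hence $\mathcal D$ is a division algebra.

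Put $\kappa=2^{1/4}$. Define homomorphisms $\iota_1,\iota_2:\mathcal D\to M_2(\mathbb R)$ by $\iota_1(\delta)=-\sqrt2$, $\iota_2(\delta)=\sqrt2$, and
$$
\iota_1(\mathbf i)=\kappa\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\iota_2(\mathbf i)=\kappa\begin{pmatrix}-1&0\\0&1\end{pmatrix},\qquad
\iota_1(\mathbf j)=\iota_2(\mathbf j)=\sqrt5\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
Then $\iota=(\iota_1,\iota_2)$ identifies $\mathcal D\otimes_{\mathbb Q}\mathbb R$ with $V$. Conjugation, reduced trace and reduced norm become adjugate, trace and determinant.

Set
$$
\Gamma=\iota\{w\in\mathcal O:\operatorname{nrd}w=1\},\qquad \Delta=\sqrt\kappa\,\iota(\mathcal O).
$$
We use the following classical theorem [V, Ch. IV, Théorème 1.1]. If a quaternion division algebra over a totally real field of degree $r$ splits at all real places, then the norm-one group of any order is discrete and cocompact in $\mathrm{SL}_2(\mathbb R)^r$. Thus $\Gamma$ is discrete and cocompact. It clearly preserves the lattice $\Delta$.

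Property 2 holds because nonzero elements of $\mathcal D$ have nonzero norm. For property 1, the identity
$$
\operatorname{adj}(A)A'=\begin{pmatrix}\det(A_1',A_2)&\det(A_2',A_2)\\ \det(A_1,A_1')&\det(A_1,A_2')\end{pmatrix}
$$
gives
$$
\kappa\,\Omega(\iota w,\iota w')=\operatorname{Tr}_{F/\mathbb Q}\operatorname{trd}(\mathbf i\,\bar w\,w')\in\mathbb Z\qquad(w,w'\in\mathcal O).\qquad\square
$$

On $V\times\mathbb R$ consider the contact form
$$
\beta=dz+\Omega(v,dv).
$$
It is preserved by the Heisenberg translations
$$
(v,z)\longmapsto\big(v+w,\ z+k-\Omega(w,v)\big),\qquad (w,k)\in V\times\mathbb R .
$$
By Lemma 1(1), those with $(w,k)\in\Delta\times\mathbb Z$ form a group. The quotient $N$ is a closed contact 9-manifold, a bundle over $V/\Delta$ with fibre $\mathbb R/\mathbb Z$. The group $\Gamma$ acts on $N$ by $\gamma[v,z]=[\gamma v,z]$ and preserves $\beta$.

## 3. An exact torus

Let $S^1=\mathbb R/2\pi\mathbb Z$, and let $E_0=\mathbb R_{>0}\times S^1\times\mathbb R$ have coordinates $(p,x,y)$.

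**Lemma 2.** *There are a 3-manifold $E$, a local diffeomorphism $(p,x,y):E\to E_0$, a 2-torus $T$, and smooth maps $\sigma:T\to E$ and $z,f:T\to\mathbb R$ such that*

1. $(\sigma,\ z \bmod 1):T\to E\times\mathbb R/\mathbb Z$ *is an embedding;*
2. $p\,dz+y\,dx=df$ *on $T$, where $p,x,y$ are pulled back by $\sigma$.*

Thus $T$ is an exact Lagrangian in $E\times\mathbb R$ that is displaced by translation in $z$. Displaceable exact Lagrangians in non-convex manifolds go back to Muller [Mul] and Murphy [Mur]. We give a direct construction of the version we need: we take an immersed torus and separate two of its sheets.

*Proof.* Write $u=p-3$. For a small constant $c_0>0$, put
$$
h(p,x)=c_0\Big(4-(u^2-2)(2-\cos x)+\tfrac12\sin2x\Big).
$$
Then
$$
h_p=-2c_0u(2-\cos x),\qquad h_x=c_0\big(\cos2x-(u^2-2)\sin x\big).
$$
The set $\{h\ge0\}$ is a compact annulus in $\{|u|<3\}$. Since $h>0$ where $u=0$, we have $h_p\ne0$ on its boundary. Hence
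$$
T=\{(p,x,\eta):\eta^2=h(p,x)\}
$$
is a smooth torus. On $T$ define
$$
y=\eta h_x,\qquad z=-\eta h_p,\qquad f=pz+\tfrac23\eta^3 .
$$
Then $p\,dz+y\,dx=d(pz)+\eta\,dh=df$. Choose $c_0$ so small that $|z|<\frac12$ on $T$.

The map $(p,x,y,z)$ is an immersion of $T$. Indeed, where $\eta\ne0$, the functions $p,x$ are local coordinates. Where $\eta=0$, the kernel of $(dp,dx)$ is spanned by $\partial_\eta$, and $dz(\partial_\eta)=-h_p\neq0$. Two distinct points have the same image, with $z$ taken modulo 1, only if they are $(p,x,\pm\eta)$ with $(p,x)$ a critical point of $h$.

*The set $\{h_x=0\}$.* On this set $\sin x\neq0$ and
$$
u^2-2=\frac1{\sin x}-2\sin x .
$$
If $\sin x>0$, the right side is at least $-1$, so $u\ne0$ and $h_p\neq0$. If $\sin x<0$, it is at most 1, so $h\ge c_0/2$. Therefore
$$
P=\{h_x=0,\ \sin x\le 0\}
$$
is a compact subset of the open set $O=\{h>0,\ \sin x<0\}$, and it contains every critical point of $h$.

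*Separating the sheets.* Choose a compact neighbourhood $W'$ of $P$ and an open set $W\supset W'$ with compact closure in $O$. The function $w=\sqrt h\,h_x$ vanishes in $O$ only on $P$. So there is $\rho>0$ with $|w|>\rho$ on $W\setminus W'$. Consider the following open subsets of $E_0$:
$$
S^0=\{(p,x)\notin W'\},\qquad S^\pm=\{(p,x)\in W,\ |y\mp w(p,x)|<\rho\}.
$$
Form $E$ from the disjoint union $S^0\sqcup S^+\sqcup S^-$ by identifying each point of $S^\pm$ over $W\setminus W'$ with the same point of $S^0$.

Over $W\setminus W'$ the sets $S^+$ and $S^-$ do not meet. They therefore remain disjoint open sets in $E$. The natural map $E\to E_0$ is a local diffeomorphism. If two distinct points have the same image, one lies in $S^+$ and the other in $S^-$. Hence $E$ is Hausdorff.

Define $\sigma(p,x,\eta)$ to be the point $(p,x,\eta h_x)$, taken in $S^0$ if $(p,x)\notin W'$ and in $S^{\operatorname{sign}\eta}$ if $(p,x)\in W$. The two definitions agree on the overlap. Over a critical point of $h$, the two points of $T$ now lie in different sheets. So $(\sigma,z\bmod1)$ is an injective immersion of a compact manifold. $\square$

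## 4. Proof of Theorem D

### The contact form

Define left-invariant 1-forms $a,b,c$ on $G$ by
$$
g^{-1}dg=\begin{pmatrix}a&b\\c&-a\end{pmatrix}.
$$
They satisfy
$$
da=-b\wedge c,\qquad db=-2a\wedge b,\qquad dc=2a\wedge c .
$$
So $a$ is a contact form, with Reeb flow $g\mapsto g\,d_t$, where $d_t=\operatorname{diag}(e^t,e^{-t})$.

On $G\times\mathbb R_s$, the form $d(sb-c)$ is symplectic, since its square is $4\,ds\wedge a\wedge b\wedge c$. This is the form underlying the Liouville domains of McDuff, Geiges and Mitsumatsu [Mc, G, Mi].

Let
$$
\widetilde Y=G\times G\times N\times\mathbb R\times E,
$$
with points $(g_1,g_2,[v,z],s,q)$. Write $a_k,b_k,c_k$ for the forms on the $k$-th copy of $G$, and put
$$
\boxed{\ \alpha=a_2+p\,(\beta+s\,b_1-c_1)+y\,dx.\ }
$$

Recall that on a product, the sum of a contact form and a primitive of a symplectic form is a contact form, with the same Reeb field. Thus $\beta+sb_1-c_1$ is a contact form on $G\times N\times\mathbb R$. Since $p>0$, the form $p(\beta+sb_1-c_1)+y\,dx$ is a primitive of a symplectic form: locally we have a symplectization times $T^*S^1$. Hence $\alpha$ is a contact form, and its Reeb flow is
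$$
\phi_t(g_1,g_2,[v,z],s,q)=(g_1,\ g_2d_t,\ [v,z],\ s,\ q).\tag{1}
$$

The group $\Gamma$ acts diagonally on $G\times G\times N$, freely and properly, and it preserves $\alpha$. The quotient $Q=\Gamma\backslash(G\times G\times N)$ is a closed connected 15-manifold. So $\alpha$ descends to the 19-manifold
$$
Y=Q\times\mathbb R\times E .
$$
By (1), the compact connected set $K=Q\times\{0\}\times\sigma(T)$ is invariant under the Reeb flow.

### The Legendrian

Define positive functions on $T$ by
$$
\mu=\frac{e^{f}}{\sqrt{2p}},\qquad \nu=\frac{e^{-f}}{\sqrt{2p}} .
$$
They satisfy
$$
2p\mu\nu=1,\qquad p(\mu\,d\nu-\nu\,d\mu)=-df.\tag{2}
$$
For $\psi\in S^1$ and $\ell\in T$ put
$$
U_\psi=\begin{pmatrix}\cos\psi&\sin\psi\\0&0\end{pmatrix},\qquad
D_\ell=\begin{pmatrix}\mu(\ell)&0\\0&\nu(\ell)\end{pmatrix}.
$$
Define $\Phi:G\times G\times S^1\times T\to\widetilde Y$ by
$$
\Phi(g_1,g_2,\psi,\ell)=\Big(g_1,\ g_2,\ \big[(g_1U_\psi,\ g_2D_\ell),\ z(\ell)\big],\ 0,\ \sigma(\ell)\Big).
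$$
This map is $\Gamma$-equivariant. It is an immersion, because $\psi\mapsto U_\psi$ and $(\sigma,z)$ are immersions.

**Claim 1.** $\Phi^*\alpha=0$.

*Proof.* For $\mathbb R^2$-valued functions $\zeta,\zeta'$ and $g\in G$ we have
$$
\det\big(g\zeta,d(g\zeta')\big)=\det\big(\zeta,\ d\zeta'+(g^{-1}dg)\zeta'\big).
$$
For $A=g_1U_\psi$ this gives
$$
\det(A_1,dA_1)+\det(A_2,dA_2)=(\cos^2\psi+\sin^2\psi)\,c_1=c_1 .
$$
For $B=g_2D_\ell$ it gives
$$
\det(B_1,dB_2)=\mu\,d\nu-\mu\nu\,a_2,\qquad \det(B_2,dB_1)=-\nu\,d\mu-\mu\nu\,a_2 .
$$
Since $s=0$ on the image of $\Phi$, the terms in $c_1$ cancel, and
$$
\Phi^*\alpha=(1-2p\mu\nu)\,a_2+p(\mu\,d\nu-\nu\,d\mu)+p\,dz+y\,dx .
$$
By (2),
$$
\Phi^*\alpha=p\,dz+y\,dx-df.\tag{3}
$$
This vanishes by Lemma 2(2). $\square$

**Claim 2.** *If $\phi_t\Phi(g_1,g_2,\psi,\ell)=\Phi(g_1',g_2',\psi',\ell')$ in $\widetilde Y$, then $t=0$ and the two arguments are equal.*

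*Proof.* By (1) we have $g_1'=g_1$, $g_2'=g_2d_t$ and $\sigma(\ell')=\sigma(\ell)$. Equality of the $N$-coordinates implies
$$
w:=\big(g_1(U_{\psi'}-U_\psi),\ \ g_2(d_tD_{\ell'}-D_\ell)\big)\in\Delta .
$$
The second row of $U_{\psi'}-U_\psi$ is zero. So the first component of $w$ is singular, and Lemma 1(2) gives $w=0$.

The two points of $V$ are therefore equal. Equality in $N$ now says that $z(\ell')\equiv z(\ell)$ modulo 1. By Lemma 2(1), $\ell'=\ell$.

Finally, $w=0$ reads $U_{\psi'}=U_\psi$ and $d_tD_\ell=D_\ell$. Hence $\psi'=\psi$ and $t=0$. $\square$

By equivariance, $\Phi$ descends to an immersion of the closed 9-manifold
$$
\Lambda=\big(\Gamma\backslash(G\times G)\big)\times S^1\times T
$$
into $Y$, with image in $K$. Any coincidence $\phi_t\Phi(\lambda)=\Phi(\lambda')$ in $Y$ lifts to one in $\widetilde Y$, after translating a lift of $\lambda'$ by an element of $\Gamma$.

Claim 2 with $t=0$ shows that $\Lambda$ is embedded. Claim 1 shows that it is Legendrian. Claim 2 with $t\ne0$ shows that it has no Reeb chord. This proves Theorem D. $\blacksquare$

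## 5. Closed manifolds

We use two results of Borman, Eliashberg and Murphy. An *almost contact structure* is given by a nowhere zero 1-form and a 2-form that is nondegenerate on its kernel.

**Extension** [BEM, Theorem 1.1]. *An almost contact structure that is a genuine contact structure near a closed set is homotopic, relative to that set, to a contact structure.*

**Embedding** [BEM, Corollary 1.4]. *Let $(M,\xi)$ be a connected overtwisted contact manifold, and $(U,\zeta)$ an open contact manifold of the same dimension. Let $j:U\to M$ be a smooth embedding. Suppose $dj$ is homotopic, through fibrewise isomorphisms, to a bundle map that takes $\zeta$ to $\xi$ and preserves their conformal symplectic structures. Then $j$ is isotopic to a contact embedding.*

For $n\ge9$ put $k=n-9$ and
$$
Y_n=Y\times T^*T^k,\qquad \alpha_n=\alpha+\lambda_{\rm can},\qquad K_n=K\times T^k,\qquad \Lambda_n=\Lambda\times T^k,
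$$
where $T^k$ is the zero section. The Reeb flow is $\phi_t\times\mathrm{id}$. So $K_n$ is compact and invariant, and $\Lambda_n\subset K_n$ is a Legendrian with no chord.

It suffices to find a contact embedding of a connected neighbourhood of $K_n$ into a closed contact manifold $(M,\xi)$ of the same dimension. Indeed, using a cutoff function we can then choose a contact form for $\xi$ that agrees near $K_n$ with $\alpha_n$, up to an overall sign. Its Reeb trajectories starting on $\Lambda_n$ stay in $K_n$ for all time, and they never return to $\Lambda_n$.

### Proof of Theorem A

Choose a compact connected smooth domain $Z\subset Y_n$ containing $K_n$ in its interior. In the symplectization $(Y_n\times\mathbb R,\ \omega=d(e^r\alpha_n))$, let $M$ be the boundary of $Z\times[-1,0]$ with corners rounded. It is a closed connected hypersurface.

The kernel of $\omega|_M$ is an orientable line field. Near $K_n\times\{0\}$ it is spanned by the Reeb field. A partition of unity gives a 1-form $\theta$ on $M$ that is nonzero on this line field and equals $\alpha_n$ near $K_n\times\{0\}$.

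Then $(\theta,\omega|_M)$ is an almost contact structure, genuine near a compact neighbourhood of $K_n\times\{0\}$. The extension theorem gives a contact structure on $M$ equal to $\ker\alpha_n$ on that neighbourhood. It is coorientable, being homotopic to $\ker\theta$. $\blacksquare$

### Proof of Theorem B

We first show that $\xi_Y=\ker\alpha$ is a trivial symplectic vector bundle. The formula for $\alpha$ also defines a contact form on
$$
\widehat Y=G\times G\times(V\times\mathbb R)\times\mathbb R\times E_0 .
$$
Let $\mathcal G$ be the semidirect product of $G\times G$ with the group of Heisenberg translations. It preserves $\alpha$ and acts simply transitively on $G\times G\times(V\times\mathbb R)$.

The slice $\mathbb R\times E_0$ is homotopy equivalent to a circle, so $\ker\alpha$ is trivial over it. Translating by $\mathcal G$ gives an invariant symplectic trivialization $\tau$ on $\widehat Y$. Pulling back along $E\to E_0$ and passing to the quotient trivializes $\xi_Y$.

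Now let $n\ge17$. Choose a compact connected smooth domain $E_1\subset E$ containing $\sigma(T)$ in its interior. Its boundary is nonempty, so it has a spine of dimension at most 2. Hence the open $(2n+1)$-manifold
$$
\mathcal W=Q\times\mathbb R\times\operatorname{int}E_1\times\mathbb R^{2k}
$$
can be isotoped into any neighbourhood of a compact subpolyhedron $\Sigma$ of dimension at most 17. The Reeb field, $\tau$ and the standard frame of $\mathbb R^{2k}$ give a framing of $\mathcal W$ adapted to the contact form $\alpha+\lambda_{\rm std}$.

By the immersion theorem for open manifolds of Hirsch and Poénaru (see [EM]), this framing is homotopic to the differential of an immersion $\mathcal W\to\mathbb R^{2n+1}$. Since $2\cdot17<2n+1$, a small perturbation makes the immersion injective on $\Sigma$. It is then an embedding near $\Sigma$. Compressing $\mathcal W$ into that neighbourhood gives an embedding $j:\mathcal W\to\mathbb R^{2n+1}$ whose differential is homotopic to the framing.

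Embed a neighbourhood of the zero section of $T^*T^k$ symplectically in $\mathbb R^{2k}$ as a product of annuli. This identifies a neighbourhood $U$ of $K_n$ with an open subset of $\mathcal W$. On the annuli, $\lambda_{\rm can}$ and $\lambda_{\rm std}$ have the same differential. So the linear path from $\alpha_n$ to $\alpha+\lambda_{\rm std}$ consists of contact forms on $U$.

Regard $\mathbb R^{2n+1}$ as a Darboux chart of the given overtwisted manifold. Then $j|_U$ satisfies the hypothesis of the embedding theorem, and $(U,\ker\alpha_n)$ admits a contact embedding. $\blacksquare$

## 6. A wandering monotone Lagrangian

**Lemma 3.** *The trivialization $\tau$ of $\xi_Y$ can be chosen so that the Maslov class of $\Lambda$ vanishes.*

*Proof.* Treat $(p,x,y,z,f)$ as independent coordinates on $J=E_0\times\mathbb R^2$, with contact form $\alpha_J=p\,dz+y\,dx-df$. The formula for $\Phi$ defines an immersion
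$$
\widehat\Phi:G\times G\times S^1\times J\to\widehat Y,
$$
and the computation leading to (3) gives $\widehat\Phi^*\alpha=\alpha_J$.

Thus the trivial rank 7 bundle $I=T(G\times G\times S^1)$ is isotropic in $\ker\alpha$ and symplectically orthogonal to $\ker\alpha_J$. Counting ranks gives
$$
\widehat\Phi^*\ker\alpha\cong\ker\alpha_J\oplus(I\otimes\mathbb C).
$$
Use the coordinates $(p,x,y,z)$ on the first summand and an invariant frame on the second. This gives a trivialization $\tau'$, which we may take invariant under $G\times G$ and under rotation of $\psi$. Here rotation of $\psi$ extends to a circle action on $\widehat Y$ preserving $\alpha$, namely right multiplication of $A$ by $\mathrm{SO}(2)$.

In the trivialization $\tau'$, the Maslov class of $\Lambda$ is the pullback of that of the immersed torus $T$ in $T^*(\mathbb R_{>0}\times S^1)$. It vanishes, because $T$ has the generating family $\eta h-\eta^3/3$.

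The determinant comparing $\tau$ with $\tau'$ is $G\times G$-invariant, so it defines a map $S^1\times J\to S^1$. We show that this map can be made null-homotopic. Its degree in $x$ can be made zero by multiplying one vector of $\tau$ by a power of $e^{ix}$.

For the degree in $\psi$, note that the circle action has fixed points, where $A=0$. There it acts on $M_2(\mathbb R)=\mathbb C^2$ through $\mathrm{SO}(2)\subset \mathrm{SU}(2)$, and trivially in the other directions. So the loop of its differentials has determinant of degree zero with respect to $\tau$. As $\widehat Y$ is connected, the same holds at every point. Since $\tau'$ is invariant under this action, the degree in $\psi$ is zero. $\square$

### Proof of Theorem C

Let $X=Y\times\mathbb R_{>0}$, with Liouville form $\lambda=r\alpha$. The Hamiltonian $r$ generates the flow $\phi_t\times\mathrm{id}$, which preserves the compact set $K'=K\times[1,2]$. Lemma 3 provides a symplectic trivialization of $TX$.

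Since $\dim X=20$ and $d\ge40$, there is a smooth embedding $(q_1,\dots,q_d):X\to\mathbb R^d$. The forms $dq_i$ span $T^*X$, so $\lambda=\sum f_i\,dq_i$ for some smooth functions $f_i$. The map $(q_i,f_i)_{i}$ embeds $X$ in $\mathbb R^{2d}=T^*\mathbb R^d$ and pulls the canonical form back to $\lambda$.

The symplectic normal bundle is stably trivial and has complex rank $m=d-10\ge30$, so it is trivial. Choose its trivialization so that, together with that of $TX$, it induces the standard homotopy class of trivializations of $\det_{\mathbb C}T\mathbb R^{2d}|_X$. This can be arranged by multiplying one normal vector by a circle-valued function.

The symplectic neighbourhood theorem now gives a symplectic embedding
$$
X'\times B\hookrightarrow\mathbb R^{2d}
$$
inducing this trivialization. Here $X'$ is a neighbourhood of $K'$ and $B\subset\mathbb R^{2m}$ is a small ball. The canonical form pulls back to $\lambda+\lambda_{\rm std}$ plus a closed form that vanishes on $X'\times\{0\}$ and is therefore exact.

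Following Mohnke [Mo], take a circle $C$ enclosing area $\varepsilon$ in the rectangle $\{0<t<\frac12,\ 1<r<2\}$, and put
$$
L'=\{(\phi_t(\lambda_0),r):\lambda_0\in\Lambda,\ (t,r)\in C\}\subset K' .
$$
Since $\Lambda$ has no chord, $L'\cong\Lambda\times C$ is embedded, and it is disjoint from its image under $\phi_k$ for every integer $k\ne0$. It is Lagrangian, with $\lambda|_{L'}=r\,dt$.

For small $\varepsilon$, the ball $B$ contains the product $T_\varepsilon$ of $m$ circles enclosing area $\varepsilon$. Set $L=L'\times T_\varepsilon$.

The Liouville class of $L$ vanishes on $H_1(\Lambda)$, and so does its Maslov class, by Lemma 3. On each of the other $m+1$ circle factors, suitably oriented, these classes take the values $\varepsilon$ and 2. Hence $L$ is monotone.

Finally, multiply the function $r$ on $X'\times B$ by a compactly supported cutoff equal to 1 near $K'\times T_\varepsilon$, and extend it by zero to $\mathbb R^{2d}$. On the invariant set $K'\times T_\varepsilon$ its flow is $\phi_t\times\mathrm{id}$. Its time-one map therefore satisfies $\varphi^k(L)\cap L=\emptyset$ for all $k\neq0$. $\blacksquare$
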